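\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathcal Q}
\newcommand\PP{\mathcal P}
\newcommand\T{\mathcal T}
\newcommand\G{\mathcal G}
\newcommand\Hm{\mathcal H^{d-1}}
\newcommand\M{\mathrm M}
\newcommand\Mb{\widetilde{\mathrm M}}
\newcommand\loc{\mathrm{loc}}
\newcommand\intd{\mathop{}\!\mathrm d}
\newcommand\mc[1]{\overline{#1}^{\,*}}
\DeclareMathOperator\var{var}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\dive{div}

\begin{document}

\title{A Short Proof of the Variation Bound for the\\ Uncentered Maximal Operator with respect to Cubes}
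\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Weigt proved that the uncentered maximal operator over cubes increases the variation of a function on $\R^d$ by at most a dimensional factor.
We give a short proof of this theorem, including its general form for complete collections of stars in an arbitrary open set.
The covering and selection arguments of the original proof are replaced by a weight on the boundaries of the level sets and a single recursion.

In an additional section we show that the same scheme yields the variation bound for the uncentered maximal operator over Euclidean balls.
\end{abstract}

\section{Introduction}

Let $f\in L^1_\loc(\R^d)$ be real-valued and write $f_Q$ for its average over a set $Q$.
The uncentered maximal function of $f$ over cubes is
\[
\M f(x)=\sup_{Q\ni x}f_Q,
\]
where $Q$ ranges over the open axis-parallel cubes.
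Kinnunen \cite{Kin} showed that the Hardy--Littlewood maximal operator is bounded on $W^{1,q}(\R^d)$ for $q>1$, and Haj\l asz and Onninen \cite{HO} asked whether a gradient bound survives at $q=1$.
For the operator $\M$, Weigt gave the following answer.

\begin{theo}[{\cite[Theorem~1.1]{Wcube}}]
\label{theo_cubes}
If $f\in L^1_\loc(\R^d)$ and $\var f<\infty$, then $\M f\in L^{d/(d-1)}_\loc(\R^d)$ and
\[
\var\M f\leq C_d\var f,
\]
with a constant $C_d$ that depends only on $d$.
\end{theo}

Our purpose is to give a short proof of Theorem~\ref{theo_cubes}.
It also proves the general results of \cite{Wcube} on complete collections of stars, which are Theorems~\ref{theo_finite} and~\ref{theo_general} below.
Only the classical facts listed in Section~\ref{sec_results} are used without proof.

In one dimension the endpoint bound is due to Tanaka \cite{Tan} and to Aldaz and P\'erez L\'azaro \cite{AP1} for the uncentered operator, and to Kurka \cite{Kur} for the centered one.
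In higher dimensions, Theorem~\ref{theo_cubes} was preceded by bounds for block decreasing functions \cite{AP2}, radial functions \cite{Lui} and characteristic functions \cite{Wchar}, and by the bound for the dyadic operator \cite{Wdyad}.
Recent preprints treat centered averages by other methods, over disks in the plane \cite{OAI} and over convex bodies with $C^{1,\theta}$ boundary in $\R^d$ \cite{Long}.

We keep the outer frame of \cite{Wcube}.
It suffices to consider finitely many cubes, and by the coarea formula one has to estimate the boundary of the union $U_\lambda$ of the cubes with $f_Q>\lambda$.
A cube in which $\{f>\lambda\}$ has high density is paid for by the boundary of $\{f>\lambda\}$.
A cube with low density is paid for by the boundaries of higher level sets inside subcubes with a large average, an idea that goes back to \cite{Wdyad}.
The difficulty is to avoid charging the same piece of boundary too often.
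In \cite[Sections~3.2--3.6]{Wcube} this takes three density classes, a Vitali covering at each scale, an algorithm that extracts an almost dyadic subfamily, a sparse mass estimate, and a further selection of subcubes at each level.

We select no subfamilies.
Instead we give a point $y$ on the boundary of $\{f>\lambda\}$ the weight
\[
\rho(y,\lambda)=\sup\{\dist(y,\R^d\setminus P):f_P>\lambda\},
\]
where $P$ ranges over the given cubes and their dyadic subcubes.
A recursion from a cube to its children shows that $(f_Q-t)|Q|$ is controlled by the weighted boundary in $Q$ at levels above $t$, provided that $f\leq t$ on a fixed portion of $Q$.
If $Q$ has side length $\ell$ and touches $\partial U_t$, then $\rho\lesssim\ell$ on $Q$ at those levels.
So the cubes of scale $\ell$ charge the point $(y,\lambda)$ an amount of order $\rho/\ell$, and only when $\ell\gtrsim\rho$.
These charges form a geometric series.
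The same series, with $\dist(y,\R^d\setminus U_\lambda)$ in place of $\rho$, settles the high density case.

The tiling property of cubes is needed only for the recursion.
Section~\ref{sec_balls}, which plays no part in the proof of Theorem~\ref{theo_cubes}, replaces this one step and gives the following result for $\Mb f(x)=\sup_{B\ni x}f_B$, where $B$ ranges over the open Euclidean balls.

\begin{theo}
\label{theo_balls}
Theorem~\ref{theo_cubes} holds with $\Mb$ in place of $\M$.
\end{theo}

This case was left open in \cite[Remark~2.14]{Wcube}, and we know of no earlier proof for $d\geq2$.
Lahti \cite{Lah} showed that if $f\in W^{1,1}(\R^d)$ and $\Mb|f|$ has locally bounded variation, then $\Mb|f|\in W^{1,1}_\loc(\R^d)$.
Theorem~\ref{theo_balls} therefore gives $\lVert\nabla\Mb|f|\rVert_1\leq C_d\lVert\nabla f\rVert_1$ for all $f\in W^{1,1}(\R^d)$.

\section{Preliminaries and core results}
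\label{sec_results}

We write $|E|$, $E^c$, $E^\circ$, $\overline E$ and $\partial E$ for the Lebesgue measure, complement, interior, closure and boundary of a set $E$.
The set of points at which a measurable set $E$ has positive upper density is $\mc E$, and $\partial_*E=\mc E\cap\mc{E^c}$.
Balls are open, $r(B)$ is the radius of $B$, and $aB$ is the concentric ball of radius $ar(B)$.
The image of $E$ under the homothety with center $x$ and ratio $s$ is
\[
E_{x,s}=\{x+s(y-x):y\in E\}.
\]
Throughout, $p=d/(d-1)$, with $p=\infty$ if $d=1$.
For an open set $\Omega\subset\R^d$ and $f\in L^1_\loc(\Omega)$ let
\[
\var_\Omega f=\sup\Bigl\{\int_\Omega f\dive\varphi:\varphi\in C^1_{\mathrm c}(\Omega;\R^d),\ |\varphi|\leq1\Bigr\},
\qquad
\var f=\var_{\R^d}f.
\]

The next two definitions are those of \cite{Wcube}.

\begin{defi}
Let $\Lambda\geq1$.
A set $Q\subset\R^d$ is a \emph{$\Lambda$-star} if it comes with a ball $B(Q)$ such that $B(Q)\subset Q\subset\overline{\Lambda B(Q)}$ and $Q$ contains every segment from a point of $Q$ to a point of $B(Q)$.
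\end{defi}

\begin{defi}
Let $L\geq2$.
A collection $\Q$ of $\Lambda$-stars is \emph{$L$-complete} if it lies in a collection $\PP$ of $\Lambda$-stars with the following two properties.
\begin{enumerate}
\item Each $Q\in\PP$ is partitioned, up to null sets, into members $P$ of $\PP$ with $|Q|/L\leq|P|<|Q|$. We call them the \emph{children} of $Q$.
\item If a child of a member of $\Q$ contains a member of $\Q$ up to a null set, then this child belongs to $\Q$.
\end{enumerate}
\end{defi}

The \emph{descendants} of $Q$ are $Q$ itself, its children, their children, and so on.
A star has between $2$ and $L$ children, so a descendant of generation $n$ has measure at most $(1-1/L)^n|Q|$.
From now on ``star'' means $\Lambda$-star.
The constants implicit in $\lesssim$ depend only on $d,L,\Lambda$ and on any parameter shown as a subscript.

We use the Lebesgue differentiation theorem, the Hardy--Littlewood maximal theorem, and the following two classical results.

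\begin{lem}[{\cite[Chapter~5]{EG}}]
\label{lem_coarea}
The functional $\var_\Omega$ is lower semicontinuous on $L^1_\loc(\Omega)$, and every $f\in L^1_\loc(\Omega)$ satisfies the coarea formula
\[
\var_\Omega f=\int_\R\Hm(\Omega\cap\partial_*\{f>\lambda\})\intd\lambda.
\]
\end{lem}

\begin{lem}[Sobolev--Poincar\'e inequality]
\label{lem_poincare}
If $Q$ is an open star, $f\in L^1_\loc(Q)$ and $\var_Qf<\infty$, then $f\in L^p(Q)$ and $\lVert f-f_Q\rVert_{L^p(Q)}\lesssim\var_Qf$.
\end{lem}

An open star is a John domain with a constant that depends only on $\Lambda$.
So for $d\geq2$ this is the inequality of \cite{Boj}, see also \cite{Haj}, extended to functions of bounded variation by the usual truncation and smoothing.
For $d=1$ it is elementary.

We prove the following two theorems in Sections~\ref{sec_finite} and~\ref{sec_approximation}, respectively.

\begin{theo}
\label{theo_finite}
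Let $\Q$ be a finite $L$-complete collection of stars whose interiors lie in an open set $\Omega$.
Let $f:\R^d\to\R$ be measurable, with $f\in L^1_\loc(\Omega)$ and $\var_\Omega f<\infty$.
Put
\[
E_\lambda=\{f>\lambda\},
\qquad
U_\lambda=\bigcup\{Q\in\Q:f_Q>\lambda\}.
\]
Then
\begin{equation}
\label{eq_finite}
\int_\R\Hm\bigl(\partial U_\lambda\setminus\mc{E_\lambda}\bigr)\intd\lambda\lesssim\var_\Omega f.
\end{equation}
\end{theo}

\begin{theo}
\label{theo_general}
Let $\Q$ be an $L$-complete collection of stars contained in an open set $\Omega$, and let $f\in L^1_\loc(\Omega)$ satisfy $\var_\Omega f<\infty$.
Then $f$ is integrable on each $Q\in\Q$, the function
\[
\M_\Q f(x)=\max\Bigl\{f(x),\sup_{x\in Q\in\Q}f_Q\Bigr\}
\]
lies in $L^p_\loc(\Omega)$, and $\var_\Omega\M_\Q f\lesssim\var_\Omega f$.
\end{theo}

These are Theorems~2.5 and~2.6 of \cite{Wcube}.
The first is stated there with $\Omega$ equal to the union of the interiors and with $\geq\lambda$ in place of $>\lambda$.
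The latter change affects the integrands for at most countably many $\lambda$.

\begin{proof}[Proof of Theorem~\ref{theo_cubes}]
The open axis-parallel cubes are $\sqrt d$-stars, and halving their sides shows that they form a $2^d$-complete collection $\Q$.
By the Lebesgue differentiation theorem $\M f\geq f$ almost everywhere.
Hence $\M f=\M_\Q f$ almost everywhere, and Theorem~\ref{theo_general} applies.
\end{proof}

The same deduction works for dyadic cubes, for cubes of all orientations, and for the cubes contained in a given open set.

\section{The finite case}
\label{sec_finite}

We fix $\Q$, $\Omega$ and $f$ as in Theorem~\ref{theo_finite}.

\subsection{Preparations}
\label{subsec_preparations}

A reader interested only in open cubes may skip the first lemma and note only that $B(Q)_{x,s}\subset Q$ for $x\in\overline Q$ and $0<s\leq1$.

\begin{lem}
\label{lem_star}
Let $Q$ be a star.
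\begin{enumerate}
\item\label{it_cone} $B(Q)_{x,s}\subset Q^\circ$ for all $x\in\overline Q$ and $0<s\leq1$.
\item\label{it_interior} $Q^\circ$ is a star with ball $B(Q)$, its closure is $\overline Q$, and it is the interior of $\overline Q$.
\item\label{it_null} For any collection of stars, the union of the closures and the union of the interiors differ by a null set.
\end{enumerate}
\end{lem}

\begin{proof}
Since $B(Q)_{x,s}$ is open, \ref{it_cone} holds for $x\in Q$ by definition and extends to $x\in\overline Q$ by approximating $x$.
This gives the first two claims in \ref{it_interior}.
The third holds because an interior point of $\overline Q$ is the center of $B(Q)_{x,s}$ for a small $s>0$ and some $x\in\overline Q$.
By \ref{it_cone}, the union of the interiors has positive upper density at each point of the union of the closures.
So \ref{it_null} follows from the Lebesgue density theorem.
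\end{proof}

Passing to interiors thus preserves all averages and can only enlarge $\partial U_\lambda$.
It also preserves completeness: if several stars have the same interior, use the children of one of them, taken from $\Q$ if possible.
\emph{We therefore assume that all stars are open.}
By \ref{it_interior}, an inclusion up to a null set between open stars is a true inclusion.
In particular the children of a star are disjoint subsets of it.

The next lemma is a special case of the improved Poincar\'e inequality \cite{BS,Hur}.

\begin{lem}
\label{lem_isoperimetric}
Let $P$ be an open star and $0<\eta\leq1/2$.
If $E$ is measurable and $|P\cap E|,|P\setminus E|\geq\eta|P|$, then
\[
|P|\lesssim_\eta\int_{P\cap\partial_*E}\dist(y,P^c)\intd\Hm(y).
\]
\end{lem}

\begin{proof}
Let $B(P)=B(z,r)$, define $s\in(0,1)$ by $s^d=1-\eta/2$, and put $P'=P_{z,s}$.
By Lemma~\ref{lem_star}\ref{it_cone} we have $\dist(y,P^c)\geq(1-s)r$ on $P'$.
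Both $P'\cap E$ and $P'\setminus E$ have measure at least $\eta|P|/2$.
Lemmas~\ref{lem_coarea} and~\ref{lem_poincare}, applied to $1_E$ on the star $P'$, now give $r^{d-1}\lesssim_\eta\Hm(P'\cap\partial_*E)$.
\end{proof}

We keep track of positions and scales with the fixed family of \emph{grid balls}
\[
\G=\{B(z,2^k):k\in\Z,\ z\in d^{-1}2^k\Z^d\}.
\]
For each ball $B$ fix a grid ball $G=G(B)$ with $r(B)/4<r(G)\leq r(B)/2$ whose center is within $r(G)/2$ of the center of $B$.
With $K=5\Lambda$ we have
\begin{equation}
\label{eq_grid}
\tfrac18B\subset G(B)\subset B,
\qquad
\overline{\Lambda B}\subset KG(B).
\end{equation}
For a star $Q$ put $G(Q)=G(B(Q))$, so that $G(Q)\subset Q$ and $\overline Q\subset KG(Q)$.

For $G\in\G$, $y\in\R^d$ and $w\geq0$ define the \emph{charge}
\[
\kappa_G(y,w)=
\begin{cases}
w/r(G)&\text{if $y\in KG$ and $w\leq2Kr(G)$,}\\
0&\text{otherwise.}
\end{cases}
\]
A point $y$ lies in $KG$ for boundedly many grid balls $G$ of each radius.
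Summing a geometric series, we obtain
\begin{equation}
\label{eq_charges}
\sum_{G\in\G}\kappa_G(y,w)\lesssim1
\qquad\text{for all $y\in\R^d$ and $w\geq0$.}
\end{equation}

Given an open set $U$, we say that a ball $G$ \emph{sees} a point $x\in\partial U$ if $x\in KG$ and $G_{x,s}\subset U$ for all $0<s\leq1$.
The following is a radial form of the Lipschitz graph argument in \cite[Section~3.2]{Wcube}.

\begin{lem}
\label{lem_seen}
The set $S$ of points of $\partial U$ seen by $G$ satisfies $\Hm(S)\lesssim r(G)^{d-1}$.
\end{lem}

\begin{proof}
Assume $G=B(0,1)$, so that $1\leq|x|<K$ on $S$.
Let $a\theta,a'\theta'\in S$, with unit vectors $\theta,\theta'$ and $1\leq a'\leq a$.
If $a'<a$, put $s=1-a'/a$.
The ball $G_{a\theta,s}=B(a'\theta,s)$ lies in $U$ and so misses $a'\theta'$, which means $s\leq a'|\theta-\theta'|$.
Thus in all cases $a-a'\leq K^2|\theta-\theta'|$, and $|a\theta-a'\theta'|\leq2K^2|\theta-\theta'|$.
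Hence $S$ is the image of a subset of the unit sphere under a $2K^2$-Lipschitz map.
\end{proof}

\subsection{Stars with high density}
\label{subsec_high}

For $G\in\G$ let $I_G$ be the set of all $\lambda\in\R$ such that
\begin{equation}
\label{eq_low}
|G\cap E_\lambda|\leq|G|/2
\quad\text{and some $Q\in\Q$ satisfies}\quad
G(Q)=G,\quad f_Q>\lambda,\quad\overline Q\not\subset U_\lambda.
\end{equation}
These are the low density levels of $G$.
Each condition is monotone in $\lambda$, so $I_G$ is a finite union of intervals.

\begin{pro}
\label{pro_high}
For every $\lambda\in\R$,
\[
\Hm\bigl(\partial U_\lambda\setminus\mc{E_\lambda}\bigr)
\lesssim
\Hm(\Omega\cap\partial_*E_\lambda)+\sum_{G\in\G:\,\lambda\in I_G}r(G)^{d-1}.
\]
\end{pro}

As in \cite{Wchar,Wcube}, we shrink a ball towards a boundary point until it is half filled by $E_\lambda$.

\begin{proof}
Put $\delta(y)=\dist(y,U_\lambda^c)$.
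We claim that each $x\in\partial U_\lambda\setminus\mc{E_\lambda}$ is seen by a grid ball $G$ for which either $\lambda\in I_G$ or
\begin{equation}
\label{eq_high}
r(G)^{d-1}\lesssim\int_{\Omega\cap\partial_*E_\lambda}\kappa_G(y,\delta(y))\intd\Hm(y).
\end{equation}
The proposition then follows by summing Lemma~\ref{lem_seen} over these balls and using \eqref{eq_charges}.

As $\Q$ is finite, $x\in\overline Q$ for some $Q\in\Q$ with $f_Q>\lambda$.
By Lemma~\ref{lem_star}\ref{it_cone}, $G(Q)$ sees $x$.
If $E_\lambda$ fills at most half of $G(Q)$, then $\lambda\in I_{G(Q)}$, because $x\notin U_\lambda$.

Otherwise consider the proportion of the ball $G(Q)_{x,s}$ that is filled by $E_\lambda$.
It is continuous in $s$ and exceeds $1/2$ at $s=1$.
It tends to $0$ as $s\to0$, since $x\notin\mc{E_\lambda}$.
Fix $s\in(0,1)$ for which it equals $1/2$, and put
\[
A=G(Q)_{x,s},\qquad B=B(Q)_{x,s},\qquad G=G(B).
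\]
Both $A$ and $G$ lie in $B\subset Q$ and have radius comparable to $r(B)$.
Moreover $x\in\overline{\Lambda B}\subset KG$, so $G$ sees $x$ by Lemma~\ref{lem_star}\ref{it_cone}.
Every $y\in A$ lies in $KG$ and satisfies
\[
\dist(y,A^c)\leq\delta(y)\leq|y-x|\leq2Kr(G).
\]
Hence Lemma~\ref{lem_isoperimetric}, applied to $A$ with $\eta=1/2$, gives \eqref{eq_high}.
\end{proof}

\subsection{A weighted mass estimate}

Let $\T$ be the countable collection of all descendants of members of $\Q$.
Applying completeness one generation at a time, we see that
\begin{equation}
\label{eq_closed}
\text{if $P\in\T$ contains a member of $\Q$, then $P\in\Q$.}
\end{equation}
Define the bounded Borel function
\begin{equation}
\label{eq_rho}
\rho(y,\lambda)=\sup\{\dist(y,P^c):P\in\T,\ f_P>\lambda\},
\end{equation}
with $\sup\emptyset=0$.
By the coarea formula,
\[
\int\varphi\intd\nu=\int_\R\int_{\Omega\cap\partial_*E_\lambda}\varphi(y,\lambda)\intd\Hm(y)\intd\lambda
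\]
defines a Borel measure $\nu$ on $\Omega\times\R$ of total mass $\var_\Omega f$.

The next proposition is the key step.
It takes the place of the sparse mass estimate of \cite{Wdyad,Wcube}.
Passing a quantile from a cube to its children, as we do in the proof, is a device familiar from local oscillation decompositions such as \cite{Ler}.

\begin{pro}
\label{pro_mass}
Let $0<\eta\leq1/(L+1)$.
If $P\in\T$ and $t\in\R$ satisfy $|P\setminus E_t|\geq\eta|P|$, then
\[
(f_P-t)_+|P|\lesssim_\eta\int_{P\times(t,\infty)}\rho\intd\nu.
\]
\end{pro}

\begin{proof}
Call such a pair $(P,t)$ \emph{admissible}.
Let $t'$ be the least number $t'\geq t$ with $|P\cap E_{t'}|\leq\eta|P|$, which exists by right continuity.
If $t<\lambda<\min\{t',f_P\}$, then Lemma~\ref{lem_isoperimetric} applies to $P$ and $E_\lambda$, and $\dist(y,P^c)\leq\rho(y,\lambda)$.
Integrating over these $\lambda$ gives
\begin{equation}
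\label{eq_step}
(f_P-t)_+|P|\leq C\int_{P\times(t,t']}\rho\intd\nu+(f_P-t')_+|P|,
\end{equation}
where $C$ is the constant of Lemma~\ref{lem_isoperimetric}.
The children $P'$ of $P$ satisfy
\[
(f_P-t')_+|P|\leq\sum_{P'}(f_{P'}-t')_+|P'|
\qquad\text{and}\qquad
|P'\cap E_{t'}|\leq\eta L|P'|\leq(1-\eta)|P'|.
\]
So each pair $(P',t')$ is again admissible, and we can iterate.
The sets of the form $P\times(t,t']$ that arise are pairwise disjoint, because siblings are disjoint and the interval of a child starts where that of its parent ends.
After $n$ steps we have
\[
(f_P-t)_+|P|\leq C\int_{P\times(t,\infty)}\rho\intd\nu+\sum_R(f_R-t_R)_+|R|,
\]
where $R$ runs over the descendants of $P$ of generation $n$ and each pair $(R,t_R)$ is admissible.
By admissibility, H\"older's inequality and Lemma~\ref{lem_poincare},
\[
\eta(f_R-t_R)_+|R|\leq\int_R|f-f_R|\lesssim|R|^{1/d}\var_Rf.
\]
The last sum is therefore $\lesssim_\eta(1-1/L)^{n/d}|P|^{1/d}\var_Pf$, which tends to $0$ as $n\to\infty$.
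\end{proof}

\subsection{Combining the results}

\begin{lem}
\label{lem_depth}
If $t\in I_G$, then $\rho(y,\lambda)=r(G)\,\kappa_G(y,\rho(y,\lambda))$ for all $y\in KG$ and $\lambda>t$.
\end{lem}

\begin{proof}
We must show that $\rho(y,\lambda)\leq2Kr(G)$.
If not, some $P\in\T$ with $f_P>t$ contains $KG$.
Let $Q$ be the star in \eqref{eq_low} for the level $t$.
Then $\overline Q\subset KG\subset P$, so $P\in\Q$ by \eqref{eq_closed}.
This gives $\overline Q\subset U_t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_finite}]
Let $G\in\G$ with $I_G\neq\emptyset$.
Among the stars $Q\in\Q$ with $G(Q)=G$, let $Q_G$ be one with the largest average.
Every $t\in I_G$ satisfies
\begin{equation}
\label{eq_admissible}
t<f_{Q_G}
\qquad\text{and}\qquad
|Q_G\setminus E_t|\geq|G|/2\geq K^{-d}|Q_G|/2.
\end{equation}
Proposition~\ref{pro_mass} with $\eta=\min\{K^{-d}/2,1/(L+1)\}$ and Lemma~\ref{lem_depth} give
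\[
r(G)^{d-1}(f_{Q_G}-t)
\lesssim\frac1{r(G)}\int_{Q_G\times(t,\infty)}\rho\intd\nu
\leq\int\kappa_G(y,\rho(y,\lambda))\intd\nu(y,\lambda).
\]
The right hand side does not depend on $t$, and $|I_G|\leq\sup_{t\in I_G}(f_{Q_G}-t)$.
So by \eqref{eq_charges},
\[
\sum_{G\in\G}r(G)^{d-1}|I_G|
\lesssim\int\sum_{G\in\G}\kappa_G(y,\rho(y,\lambda))\intd\nu(y,\lambda)
\lesssim\var_\Omega f.
\]
Integrating Proposition~\ref{pro_high} over $\lambda$ now proves \eqref{eq_finite}.
\end{proof}

\section{Local integrability and approximation}
\label{sec_approximation}

The passage to infinite collections follows the lines of \cite[Section~4]{Wcube}.

\begin{lem}
\label{lem_integrable}
Let $\Q$ be any collection of open stars in an open set $\Omega$, and let $f\in L^1_\loc(\Omega)$ satisfy $\var_\Omega f<\infty$.
Then $\M_\Q f\in L^p_\loc(\Omega)$.
\end{lem}

\begin{proof}
Let $A$ be a ball of radius $a$ with $2A\subset\Omega$.
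By Lemma~\ref{lem_poincare}, $g=|f|1_{2A}$ lies in $L^p(\R^d)$.
Let $Q\in\Q$, $x\in A\cap Q$ and $r=r(B(Q))$.
If $2\Lambda r\leq a$, then $Q\subset2A$ and $|f_Q|\lesssim\Mb g(x)$.
Otherwise take $s=a/(2\Lambda r)$.
The ball $B=B(Q)_{x,s}$ has radius $a/(2\Lambda)$ and lies in $Q\cap2A$, so
\[
|f_Q|\leq|f_B|+|B|^{-1/p}\lVert f-f_Q\rVert_{L^p(Q)}\lesssim a^{-d}\lVert g\rVert_1+a^{1-d}\var_\Omega f.
\]
Thus on $A$ the function $|\M_\Q f|$ is at most a constant plus a multiple of $g+\Mb g$.
The latter lies in $L^p$ by the maximal theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_general}]
By Lemmas~\ref{lem_poincare} and~\ref{lem_star}, $f$ is integrable on each $Q\in\Q$.
For rational $q$ consider the collection $\{Q\in\Q:f_Q>q\}$.
Lemma~\ref{lem_star}\ref{it_null}, applied to each of these, shows that $\M_\Q f$ changes only on a null set if the stars are replaced by their interiors or their closures.
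So we may again assume that all stars are open, and Lemma~\ref{lem_integrable} gives $\M_\Q f\in L^p_\loc(\Omega)$.

By the Lindel\"of property, each of these collections has a countable subcollection with the same union.
List the stars of all these subcollections as $Q_1,Q_2,\ldots$.
Then $\M_{\{Q_1,\ldots,Q_n\}}f$ increases pointwise to $\M_\Q f$.
Let $\Q_n$ consist of those descendants of $Q_1,\ldots,Q_n$ that contain one of $Q_1,\ldots,Q_n$.
This collection is finite because the measures of descendants decay geometrically.
It is $L$-complete by construction, and it lies in $\Q$ because $\Q$ is complete.
By dominated convergence, $\M_{\Q_n}f\to\M_\Q f$ in $L^1_\loc(\Omega)$.

Extend $f$ by zero outside $\Omega$, and let $E_\lambda$ and $U_\lambda$ be the sets of Theorem~\ref{theo_finite} for $\Q_n$.
Within $\Omega$ we have $\{\M_{\Q_n}f>\lambda\}=U_\lambda\cup E_\lambda$.
A point of $\partial_*(U_\lambda\cup E_\lambda)$ lies in $\partial_*E_\lambda$ if it belongs to $\mc{E_\lambda}$, and in $\partial U_\lambda$ if it does not.
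The coarea formula and Theorem~\ref{theo_finite} therefore give
\begin{equation}
\label{eq_variation}
\var_\Omega\M_{\Q_n}f
\leq\var_\Omega f+\int_\R\Hm\bigl(\partial U_\lambda\setminus\mc{E_\lambda}\bigr)\intd\lambda
\lesssim\var_\Omega f.
\end{equation}
The theorem follows by lower semicontinuity.
\end{proof}

This completes the proofs of Theorems~\ref{theo_cubes}, \ref{theo_finite} and~\ref{theo_general}.

\section{Balls}
\label{sec_balls}

We now prove Theorem~\ref{theo_balls}.
Let $\Omega=\R^d$ and let $f\in L^1_\loc(\R^d)$ with $\var f<\infty$.
We regard a ball $Q$ as a $2$-star with $B(Q)=Q$, so that $K=10$ and $2Q\subset KG(Q)$.
Implicit constants in this section depend only on $d$.

\subsection{Non-monotonicity}

For balls, Proposition~\ref{pro_mass} will hold up to an error that measures how far $f$ is from being monotone on lines.
Let $\sigma_f(y,h)$ be the distance from $f(y)$ to the closed interval with endpoints $f(y-h)$ and $f(y+h)$.
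The principle that non-monotonicity, summed over all scales, is bounded by the perimeter is taken from Cheeger, Kleiner and Naor \cite{CKN}.
We need it in the following form.

\begin{lem}
\label{lem_monotone}
We have $\displaystyle\int_{\R^d}\int_{\R^d}\frac{\sigma_f(y,h)}{|h|^{d+1}}\intd h\intd y\lesssim\var f$.
\end{lem}

\begin{proof}
By mollification and Fatou's lemma we may assume that $f$ is smooth.
Write $h=\tau\theta$ in polar coordinates and apply Fubini's theorem on the lines parallel to $\theta$.
It then suffices to show that every smooth $g:\R\to\R$ satisfies
\[
\int_\R\int_0^\infty\sigma_g(s,\tau)\frac{\intd\tau}{\tau^2}\intd s
\leq2\int_\R\#\{g=\lambda\}\intd\lambda=2\int_\R|g'|.
\]
Now $\sigma_g(s,\tau)$ is the measure of the set of $\lambda$ that strictly separate $g(s)$ from both $g(s-\tau)$ and $g(s+\tau)$.
For such $\lambda$, the component $J$ of $\{g\neq\lambda\}$ that contains $s$ is bounded, and $\tau\geq|J|/2$.
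For fixed $\lambda$ there are at most $\#\{g=\lambda\}$ bounded components, and each contributes at most $\int_J\int_{|J|/2}^\infty\tau^{-2}\intd\tau\intd s=2$.
\end{proof}

\subsection{The mass estimate for balls}

Let $\Q$ be a finite collection of balls, and let $R$ be the largest of their radii.
Assume that $\Q$ is \emph{saturated}: every grid ball of radius at most $R$ that contains a member of $\Q$ belongs to $\Q$.
Any finite collection can be saturated by adding finitely many grid balls.
Let $\T$ now consist of $\Q$ and all grid balls of radius at most $R$, and define $\rho$ by \eqref{eq_rho}.
Then \eqref{eq_closed} holds, and hence so does Lemma~\ref{lem_depth}.
Proposition~\ref{pro_high} remains valid because its proof did not use completeness.
For a ball $Q$ of radius $r$ put
\[
e(Q)=\frac1{|Q|}\int_{2Q}\int_{|h|<2r}\sigma_f(y,h)\intd h\intd y.
\]

\begin{pro}
\label{pro_massballs}
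If $Q\in\Q$ and $|Q\setminus E_t|\geq K^{-d}|Q|/2$, then
\[
(f_Q-t)_+|Q|\lesssim\int_{2Q\times(t,\infty)}\rho\intd\nu+e(Q).
\]
\end{pro}

\begin{proof}
Let $r=r(Q)$.
Fix $\gamma=\gamma(d)\in(0,1)$ such that $|B(z,2r)\setminus B(y,2r)|\leq|Q|/8$ whenever $|y-z|<\gamma r$.
Put $\beta=(\gamma/8)^d/2$ and $\varepsilon=2^{-d-3}\beta$, so that $\beta\leq1/16$ and $\varepsilon\leq\beta/16$.

\emph{Step 1: Reduction to small density.}
Let $t'\geq t$ be least with $|Q\cap E_{t'}|\leq\varepsilon|Q|$.
The proof of \eqref{eq_step}, with $\eta=\min\{\varepsilon,K^{-d}/2\}$ in Lemma~\ref{lem_isoperimetric}, shows that it suffices to bound $(f_Q-t')_+|Q|$.
Subtracting a constant from $f$, we may assume that $t'=0$, and then also that $f_Q>0$.
Let $m\geq f_Q$ be the average of $f_+$ over $Q$.
We will show that
\begin{equation}
\label{eq_goalballs}
m|Q|\lesssim\int_{2Q\times(0,\infty)}\rho\intd\nu+e(Q).
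\end{equation}
Since $f_Q>0$, the average of $f_-$ over $Q$ is at most $m$.
By Chebyshev's inequality,
\begin{equation}
\label{eq_bulk}
|Q\cap\{-2m\leq f\leq0\}|\geq(1/2-\varepsilon)|Q|\geq|Q|/4.
\end{equation}

\emph{Step 2: A point near which $f$ is large.}
Put
\[
N(z)=\frac1{\beta|Q|}\int_{|h|<2r}\sigma_f(z,h)\intd h.
\]
Then $\sigma_f(z,h)\leq N(z)$ for all $|h|<2r$ outside a set of measure at most $\beta|Q|$.
For these $h$, one of the values $f(z\pm h)$ is at least $f(z)-N(z)$, and one is at most $f(z)+N(z)$.
By the symmetry $h\mapsto-h$, every ball $B$ with center $z$ and radius at most $2r$ satisfies
\begin{equation}
\label{eq_half}
|B\cap\{f\geq f(z)-N(z)\}|,\ |B\cap\{f\leq f(z)+N(z)\}|\ \geq\ \frac{|B|-\beta|Q|}2.
\end{equation}
Since $\int_{2Q}N=e(Q)/\beta$, we may assume that $\int_{2Q}N\leq m|Q|/2$, for otherwise \eqref{eq_goalballs} holds.
Then $\int_{Q\cap E_0}(f-N)\geq m|Q|/2$, while $|Q\cap E_0|\leq\varepsilon|Q|$.
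So there is a point $y\in Q$ with
\[
f(y)-N(y)\geq H,\qquad\text{where }H=\frac m{2\varepsilon}.
\]

\emph{Step 3: A lower bound near $y$.}
We claim that $f(z)\geq-2m-N(z)$ for all $z\in B(y,\gamma r)$.
Suppose that this fails at $z$, and let $B=B(y,2r)\supset Q$.
By \eqref{eq_half} at $y$, by \eqref{eq_half} at $z$ and the choice of $\gamma$, and by \eqref{eq_bulk}, the disjoint sets $\{f\geq H\}$, $\{f<-2m\}$ and $\{-2m\leq f\leq0\}$ meet $B$ in measure at least
\[
\frac{|B|-\beta|Q|}2,
\qquad
\frac{|B|-\beta|Q|}2-\frac{|Q|}8
\qquad\text{and}\qquad
\frac{|Q|}4,
\]
respectively.
These numbers add up to more than $|B|$, which proves the claim.

\emph{Step 4: A grid ball with a large average.}
Let $A=G(B(y,\gamma r))\in\T$ and $B'=B(y,\gamma r/8)$.
By \eqref{eq_grid} we have $B'\subset A\subset B(y,\gamma r)\subset2Q$, and so $2\beta|Q|=|B'|\leq|A|\leq|Q|$.
Applying \eqref{eq_half} to $B'$ gives $|A\cap\{f\geq H\}|\geq\beta|Q|/2$.
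With Step~3 it follows that
\[
\int_Af\geq\frac{\beta H|Q|}2-2m|A|-\int_AN
\geq\Bigl(\frac\beta{4\varepsilon}-\frac52\Bigr)m|Q|\geq m|A|.
\]
Moreover $B'\cap Q$ contains the ball $Q_{y,\gamma/16}$, which has measure $16\varepsilon|Q|$, so $|A\setminus E_0|\geq\varepsilon|Q|$.
For every $\lambda\in(0,m)$ we thus have $f_A>\lambda$ and $|A\cap E_\lambda|,|A\setminus E_\lambda|\geq\varepsilon|A|$.
Lemma~\ref{lem_isoperimetric} now yields
\[
m|Q|\lesssim m|A|\lesssim\int_{A\times(0,m)}\rho\intd\nu,
\]
which proves \eqref{eq_goalballs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo_balls}]
Let $\Q$ be finite and saturated.
For each $G$ with $I_G\neq\emptyset$ choose $Q_G$ as in the proof of Theorem~\ref{theo_finite}.
Then $2Q_G\subset KG$, so \eqref{eq_admissible}, Proposition~\ref{pro_massballs} and Lemma~\ref{lem_depth} give
\[
r(G)^{d-1}|I_G|\lesssim\int\kappa_G(y,\rho(y,\lambda))\intd\nu(y,\lambda)+\frac{e(Q_G)}{r(G)}.
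\]
By \eqref{eq_charges}, the sum of the first terms over $G$ is $\lesssim\var f$.
For the second terms, note that $2r(G)\leq r(Q_G)<4r(G)$ and that the balls $KG$ of a given radius have bounded overlap.
By Lemma~\ref{lem_monotone},
\[
\sum_G\frac{e(Q_G)}{r(G)}
\lesssim\sum_{k\in\Z}2^{-k(d+1)}\int_{\R^d}\int_{|h|<2^{k+3}}\sigma_f(y,h)\intd h\intd y
\lesssim\var f.
\]
Integrating Proposition~\ref{pro_high} shows that \eqref{eq_finite} holds for $\Q$.

Finally, $\Mb f\geq f$ almost everywhere, so $\Mb f\in L^p_\loc(\R^d)$ by Lemma~\ref{lem_integrable}.
Choose balls $Q_1,Q_2,\ldots$ by the Lindel\"of property as in the proof of Theorem~\ref{theo_general}, and let $\Q_n$ be a finite saturated collection that contains $Q_1,\ldots,Q_n$.
Then $\M_{\Q_n}f\to\Mb f$ in $L^1_\loc(\R^d)$, and \eqref{eq_variation} holds for each $n$.
Lower semicontinuity finishes the proof.
\end{proof}

\end{document}
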